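\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathcal R}
\newcommand{\K}{\mathcal K}
\newcommand{\tow}{\operatorname{tow}}
\newcommand{\Hyp}{\operatorname{Hyp}}
\newcommand{\Exc}{\operatorname{Exc}}
\newcommand{\Eq}{\mathsf{Eq}}
\newcommand{\Agr}{\mathsf{Agr}}
\newcommand{\Bit}{\mathsf{Bit}}
\newcommand{\su}{\mathrm{sum}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Polynomial or Tower: Tight Bounds in the Removal Lemma for Tournaments}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A large $n$-vertex tournament that cannot be made $H$-free by reversing fewer than $\varepsilon n^2$ edges has at least $f^*_H(\varepsilon)n^h$ copies of $H$. Fox, Gishboliner, Shapira and Yuster showed that $f^*_H$ is polynomial exactly when $H$ is $2$-colorable. For all other $H$, they left $1/f^*_H$ between a quasi-polynomial and a tower.

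We close this gap for every tournament $H$ that is sufficiently connected and indecomposable. If such an $H$ is not $2$-colorable, then $1/f^*_H(\varepsilon)$ is a tower of height $\Theta(1/\varepsilon)$. This applies to large Paley tournaments, to random $3$-colorable tournaments, and even to some tournaments that are one edge reversal away from being $2$-colorable. For all of these the removal lemma is much harder in tournaments than in general digraphs. We also show that it is NP-hard to distinguish the tournaments with a polynomial bound from those that require a tower.
\end{abstract}

\section{Introduction}

\subsection{Background and motivation}

Fix an oriented graph $H$ on $h$ vertices. An $n$-vertex tournament is \emph{$\varepsilon$-far} from being $H$-free if at least $\varepsilon n^2$ of its edges must be reversed in order to obtain a tournament with no copy of $H$. Let $f^*_H(\varepsilon)$ be the supremum of all $\delta$ such that, for large $n$, every such tournament has at least $\delta n^h$ copies of $H$. The tournament version of the Ruzsa--Szemer\'edi removal lemma \cite{RS} says that $f^*_H(\varepsilon)>0$. We write $f_H$ for the corresponding function for general digraphs, in which edges are deleted rather than reversed.

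The main question about any removal lemma is whether the enormous bounds given by the regularity method are needed. Gowers \cite{Gowers} proved that they are needed in the regularity lemma itself, but this gives no lower bound for removal. Most of the work on the question has gone into identifying the patterns with a polynomial bound. This was done by Alon \cite{Alon} for graphs and by Alon and Shapira \cite{AS} for digraphs. See the survey \cite{GS}, and \cite{OpenAI,Yoshida} for recent results on ordered matrices and induced subgraphs.

Fox, Gishboliner, Shapira and Yuster \cite{FGSY} asked whether removal becomes easier when the host is a tournament. Call $H$ \emph{$k$-colorable} if $V(H)$ is a union of $k$ acyclic sets. They proved that $f^*_H$ is polynomial if $H$ is $2$-colorable, and that otherwise $f^*_H(\varepsilon)\le\varepsilon^{\Omega(\log(1/\varepsilon))}$. The latter bound comes from Behrend's construction, and to our knowledge it has not been improved for any $H$. It leaves open whether the regularity method is needed for even one forbidden tournament.

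For comparison, let $\tow(0)=1$, $\tow(i+1)=2^{\tow(i)}$ and $\tow(x)=\tow(\lfloor x\rfloor)$. Fox's proof of the graph removal lemma \cite{Fox} extends to digraphs, and gives $1/f_H(\varepsilon)\le\tow(O_H(\log(1/\varepsilon)))$. For induced subgraphs, Conlon and Fox \cite{CF} obtained a tower of height polynomial in $1/\varepsilon$.

\subsection{Our main results}

We show that once $H$ is sufficiently connected, the failure of $2$-colorability takes the bound directly from a polynomial to the worst possible tower. Two notions of connectivity are involved. A tournament is \emph{$K$-strong} if it has more than $K$ vertices and stays strongly connected after the deletion of any fewer than $K$ of them. The second notion strengthens the usual notion of a prime tournament. A vertex is \emph{homogeneous} to a set if it dominates all of the set or is dominated by all of it.

\begin{definition}
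A \emph{$K$-cluster} in a tournament $H$ is a set $S=A\cup B$, where $A,B$ are disjoint, possibly empty, transitive sets, each divided into at most $K$ intervals of its transitive order, such that some interval has at least two vertices and every vertex outside $S$ is homogeneous to each interval. We call $H$ \emph{$K$-prime} if no proper subset of $V(H)$ is a $K$-cluster.
\end{definition}

When $h\ge3$, the set $V(H)$ is itself a $K$-cluster precisely if $H$ is $2$-colorable. As we will see, $K$-strong $K$-prime tournaments are typical on both sides of this divide.

\begin{theorem}\label{thm:main}
There is an absolute constant $K$ such that the following holds for every $K$-strong $K$-prime tournament $H$, with suitable $c,C>0$ depending on $H$ and for all small $\varepsilon$. If $H$ is $2$-colorable then $1/f^*_H(\varepsilon)\le\varepsilon^{-C}$, and otherwise
\[
\tow(c/\varepsilon)\le 1/f^*_H(\varepsilon)\le\tow(C/\varepsilon).
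\]
\end{theorem}

The first alternative is from \cite{FGSY}. Our upper bound in the second one holds for every oriented graph $H$. To give examples, let $H(k,N)$ be the random tournament consisting of $k$ transitive classes of size $N$, with all other edges oriented independently and uniformly.

\begin{corollary}\label{cor:examples}
We have $1/f^*_H(\varepsilon)=\tow(\Theta_H(1/\varepsilon))$ for every large Paley tournament, and with probability tending to $1$ for each of the following.
\begin{enumerate}
\item A uniformly random tournament.
\item $H(k,N)$, for any fixed $k\ge3$.
\item $H(2,N)$, with the edge between the first and third vertices of one class reversed.
\end{enumerate}
\end{corollary}

So the question of \cite{FGSY} has a negative answer for almost every tournament $H$: the tower height needed in tournaments is exponentially larger than in general digraphs. By Item 3, reversing a single edge of $H$ can turn a polynomial bound into a tower.

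It was also shown in \cite{FGSY} that recognizing the tournaments with a polynomial bound is NP-hard. This remains so under the strongest possible promise.

\begin{theorem}\label{thm:NP}
Given a tournament $H$, it is NP-hard to distinguish the case in which $f^*_H$ is polynomial from the case in which $1/f^*_H(\varepsilon)=\tow(\Theta_H(1/\varepsilon))$.
\end{theorem}

Our lower bound does not use Ruzsa--Szemer\'edi graphs. Between two transitive sets one can store arbitrary binary relations without creating $H$. We attach auxiliary vertices so that $H$-freeness forces these relations to obey a fixed list of implications. Starting from typical edges, most of which survive any cheap repair, the implications force edges of rarer and rarer types. Equality of strings of length $L$ is derived from equality of strings of length $(\log L)^{O(1)}$, and this step is repeated $\Theta(1/\varepsilon)$ times. Only the rarest edges lie in copies of $H$.

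Two tools from computer science make the derivation robust. These are local decoding of Reed--Muller codes, which goes back to Beaver and Feigenbaum \cite{BF}, and secret-shared proofs in the manner of Ishai, Kushilevitz, Ostrovsky and Sahai \cite{IKOS}. The upper bound combines the cylinder iteration of Conlon and Fox \cite{CF} with the entropy increment of Fox \cite{Fox}.

We do not determine $f^*_H$ for all $H$. The constant $K$ is large, and Theorem \ref{thm:main} gives no lower bound for small or poorly connected tournaments. Our construction also relies on the fact that reversing an edge may create copies of $H$, so it says nothing about the triangle removal lemma.

\subsection{Organization}

Section \ref{sec:prelim} collects four short lemmas. In Section \ref{sec:lower} we derive the lower bound from a lemma about binary relations, which is proved in Section \ref{sec:key}. The upper bound is proved in Section \ref{sec:upper}. Section \ref{sec:np} contains the proofs of Corollary \ref{cor:examples} and Theorem \ref{thm:NP}.

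\section{Preliminary Lemmas}\label{sec:prelim}

\begin{lemma}\label{lem:rigid}
For every $r$, every large enough tournament has vertices $v_1,\dots,v_r$, with $v_i\to v_j$ for $i<j$, such that reversing any nonempty set of edges among them gives a non-isomorphic tournament.
\end{lemma}

\begin{proof}
Take a large transitive subtournament. By the Erd\H{o}s--Szekeres theorem, it contains $v_1,\dots,v_r$ whose out-degrees $d_i$ in the whole tournament either are non-decreasing or satisfy $d_{i+1}\le d_i-r$ for all $i$. Reverse $m\ge1$ edges among these vertices, and let $\Delta_i$ be the change in $d_i$. The first vertex incident with a reversed edge has $\Delta_i<0$, so $0<\sum\Delta_i^2\le 2m(r-1)$. The sum of the squared out-degrees changes by $\sum\Delta_i^2+2\sum(d_j-d_i)$, where the last sum is over the reversed edges $v_i\to v_j$. This is positive in the first case and negative in the second.
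\end{proof}

For $a\in\F_q^{10}$ and $s\in\F_q$, put $\Hyp(a,s)=\{x\in\F_q^{10}:\ip ax=s\}$. We call $a$ \emph{$\theta$-exceptional} for a function $w:\F_q^{10}\to[0,1]$ if $a=0$, or if for some $s$ the mean of $w$ on $\Hyp(a,s)$ differs from its overall mean by more than $\theta$. Sets are identified with their indicator functions. The next lemma is a standard mixing estimate.

\begin{lemma}\label{lem:hyp}
At most $1+q^2/\theta^2$ vectors are $\theta$-exceptional for $w$. Moreover, if $q\ge17$ and $A,B\subseteq\F_q^{10}$ have size at least $q^8/4$, then every $s\in\F_q$ equals $\ip ab$ for some $a\in A$ and $b\in B$.
\end{lemma}

\begin{proof}
Let $\chi$ be a nontrivial additive character and put $\hat w(a)=\E_x\,w(x)\chi(\ip ax)$. For $a\ne0$, the mean of $w$ on $\Hyp(a,s)$ is $\sum_{\lambda\in\F_q}\hat w(\lambda a)\chi(-\lambda s)$. Its squared distance from $\hat w(0)$ is at most $q\sum_{\lambda\ne0}|\hat w(\lambda a)|^2$. By Parseval's identity these bounds sum, over $a\neq 0$, to at most $q^2$. This proves the first assertion. For the second, take $w=1_B$ and $\theta=1/(8q^2)$, and note that $|A|>1+64q^6$.
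\end{proof}

Next we describe a code. Given $d$, let $r$ be minimal with $2^r\ge2d+2$. Let $F=\F_{2^r}$, identified additively with $\F_2^r$, and identify $[2^d]$ with $\{0,1\}^d\subseteq F^d$ by binary expansion. A string $y\in\{0,1\}^{2^d}$ extends uniquely to a multilinear polynomial $\hat y:F^d\to F$. A \emph{position} is a pair $\alpha=(x,\lambda)\in F^d\times\F_2^r$, and we put $y(\alpha)=\ip{\lambda}{\hat y(x)}\in\F_2$.

A set $X$ of positions \emph{decodes} $i\in[2^d]$ if there are $v\in F^d$ and $d+1$ distinct $s\in F$ for each of which $\{\lambda:(i+sv,\lambda)\in X\}$ spans $\F_2^r$. In this case the bits $y(\alpha)$, $\alpha\in X$, determine the bit $y_i$, because $\hat y(i+sv)$ has degree at most $d$ in $s$.

\begin{lemma}\label{lem:code}
For every $i$, every set containing at least $9/10$ of the positions has a subset of size at most $r(d+1)$ that decodes $i$.
\end{lemma}

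\begin{proof}
Call $x\in F^d$ good if $(x,\lambda)$ is in the set for more than half of all $\lambda$. These $\lambda$ then contain a basis. At least $4/5$ of the points are good. For $s\ne0$ and uniform $v$, the point $i+sv$ is uniform. So for some $v$ it is good for at least $\frac45(2^r-1)\ge d+1$ values of $s$.
\end{proof}

Our last lemma reduces a system of quadratic equations to equalities between objects, each of which looks random. Let $\Sigma=F^L$ for some finite field $F$. Let $Q:\Sigma^k\to\Sigma^k$ be a map whose coordinates are polynomials of degree at most $2$ over $F$. We call \emph{inputs} $x_1,\dots,x_j\in\Sigma$ \emph{solvable} if they are the first $j$ blocks of a zero of $Q$. Since a monomial involves at most two variables, we can write
\[
Q(w_1+w_2+w_3)=Q_1(w_1,w_2)+Q_2(w_2,w_3)+Q_3(w_3,w_1).
\]
A \emph{certificate} consists of three \emph{verifiers} and $j$ \emph{dealers}, each holding $3k$ \emph{registers} with values in $\Sigma$. Write the registers of verifier $i\in\mathbb Z_3$ as $(w_i,w_i',r_i)\in(\Sigma^k)^3$, and the first three registers of dealer $\ell$ as $s_{\ell,1},s_{\ell,2},s_{\ell,3}$. The certificate is \emph{valid} if for all $i$ and $\ell$,
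\begin{equation}\label{eq:cert}
w_i'=w_{i+1},\qquad r_i+Q_i(w_i,w_i')=r_{i+1},\qquad s_{\ell,i}=(w_i)_\ell,\qquad s_{\ell,1}+s_{\ell,2}+s_{\ell,3}=x_\ell .
\end{equation}
A \emph{feature} is one of the following maps $\Sigma^{3k}\to\Sigma$: a single register, the sum of the first three registers, or a block of $r+Q_i(w,w')$. Every feature of a uniform element is uniform, and (\ref{eq:cert}) is a list of $O(k)$ equalities between features and inputs.

\begin{lemma}\label{lem:cert}
Inputs that have a valid certificate are solvable. Conversely, for solvable inputs there is a random valid certificate in which each verifier is uniform in $\Sigma^{3k}$, and dealer $\ell$ is uniform subject to $s_{\ell,1}+s_{\ell,2}+s_{\ell,3}=x_\ell$.
\end{lemma}

\begin{proof}
Summing the second equality over $i$ gives $Q(w_1+w_2+w_3)=0$, and the last two equalities show that this zero begins with $x_1,\dots,x_j$. Conversely, given such a zero $w$, choose $w_1,w_2,w_3$ uniformly subject to having sum $w$. Choose $r_1$ and the unused registers of the dealers uniformly and independently, and let (\ref{eq:cert}) determine the rest. Any two of the $w_i$ are independent and uniform, and each $r_i$ is uniform given $w_1,w_2,w_3$.
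\end{proof}

\section{The Lower Bound}\label{sec:lower}

The goal of this section is the following form of the lower bound in Theorem \ref{thm:main}.

\begin{theorem}\label{thm:lower}
There are absolute constants $K$ and $c>0$ with the following property. Let $H$ be a $K$-strong $K$-prime tournament on $h$ vertices that is not $2$-colorable. For all small $\varepsilon$ and large $n$, some $n$-vertex tournament is $\varepsilon$-far from being $H$-free and has at most $n^h/\tow(c/(h^2\varepsilon))$ copies of $H$.
\end{theorem}

Let $\K$ be a finite set, whose members we call \emph{kinds}. A \emph{structure} on a finite set $U$ is a family $\R=(R_\kappa)_{\kappa\in\K}$ of subsets of $U^2$. We say that $\kappa(u,v)$ \emph{holds} in $\R$ if $(u,v)\in R_\kappa$.

A \emph{rule} is a simple bipartite graph whose edges are oriented and labeled by kinds. Its vertices are called \emph{variables}. One edge is the \emph{conclusion}, the others are the \emph{hypotheses}, and every variable lies in some hypothesis. A structure is \emph{closed} under the rule if, for every map from the variables to $U$ under which all hypotheses hold, the conclusion holds too. The map need not be injective.

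\begin{lemma}\label{lem:key}
There are a finite set of kinds $\K$ with a distinguished member $\bot$, a finite set of rules, and $\eta>0$, such that for every large prime $p$ there is a closed structure $\R$ on some set $U$ with the following properties.
\begin{enumerate}
\item $|R_\bot|\le|U|^2/\tow(p)$.
\item If $\R'$ is closed, $R'_\kappa\subseteq R_\kappa$ for all $\kappa$, and $\sum_\kappa|R_\kappa\setminus R'_\kappa|\le\eta|U|^2/p$, then $R'_\bot\ne\emptyset$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:lower}]
We first arrange the relations so that every violation of a rule looks like a transitive tournament. Consider $k\times k$ matrices in which each entry is a constant, $0$ or $1$, or else a \emph{label}. A label consists of a kind, an orientation (row to column or column to row), and a \emph{sign} in $\{0,1\}$. We want some entry to have kind $\bot$, and we want the following for every entry of kind $\kappa$ and sign $s$, and every rule whose conclusion has kind $\kappa$. There is an injective \emph{placement} of one side of the rule on rows and of the other side on columns, such that
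\begin{itemize}
\item the conclusion falls on the given entry, with the correct orientation;
\item each hypothesis falls on an entry with the correct kind and orientation, and with sign $1-s$;
\item all other entries in the submatrix formed by these rows and columns are the constant $1-s$.
\end{itemize}
Choose the entries independently and uniformly. For a given entry and rule there are $\Omega(k)$ candidate placements sharing no other entry, and each succeeds with probability $\Omega(1)$. By the union bound, a suitable matrix exists for some absolute constant $k$. Let $K>2k$ be large enough for Lemma \ref{lem:rigid} with $r=2k$, and let $v_1,\dots,v_{2k}\in V(H)$ be given by that lemma.

\medskip\noindent\textbf{The construction.}
Let $p$ be a large prime, and take $\R$ and $U$ from Lemma \ref{lem:key}. The \emph{main parts} $A_1,\dots,A_k,B_1,\dots,B_k$ are disjoint copies of $U$. Make $\bigcup A_i$ transitive with $A_1,\dots,A_k$ as consecutive intervals, and likewise $\bigcup B_j$. The edge between $a\in A_i$ and $b\in B_j$ has \emph{value} $1$ if $a\to b$, and value $0$ otherwise. If entry $(i,j)$ is a constant, we give the edge that value. If the entry has kind $\kappa$ and sign $s$, then the edge \emph{represents} $\kappa(a,b)$ or $\kappa(b,a)$, according to the orientation of the entry. We give it value $s$ if the represented assertion holds in $\R$, and value $1-s$ otherwise.

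A \emph{constraint} is a list $(X_1,\dots,X_r)$ of distinct main parts. Vertices $x_i\in X_i$ \emph{violate} it if $x_i\to x_j$ for all $i<j$. We use the following constraints.
\begin{itemize}
\item[(a)] The list $(X',X)$, whenever $X\to X'$ and the two parts are on the same side or meet in a constant entry.
\item[(b)] For each placement, the list of its rows in increasing order and its columns in increasing order. The rows come first if $s=0$, and the columns come first if $s=1$.
\item[(c)] For one entry of kind $\bot$, the list of its two parts, ordered so that an edge violates it exactly when its value equals the sign of the entry.
\end{itemize}
No constraint of type (a) is violated. In a violation of type (b), all edges between the rows and the columns have value $1-s$, so the hypotheses hold and the conclusion fails. This is impossible because $\R$ is closed. Constraint (c) is violated by exactly $|R_\bot|$ pairs.

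For the $j$th constraint $(X_1,\dots,X_r)$, add a set $Z_j$ obtained from $H-\{v_1,\dots,v_r\}$ by replacing each vertex $w$ with a transitive \emph{auxiliary part} of size $|U|$. Join this part to $X_i$ in the way $w$ is joined to $v_i$, and let it dominate all other main parts. Put $Z_j\to Z_{j'}$ for $j<j'$. The resulting tournament $T_0$ has $m=\Theta(h)$ parts, where $m$ does not depend on $p$. To obtain $T$, replace each vertex of $T_0$ by a transitive set of size $\lfloor n/(m|U|)\rfloor$. Then add the remaining vertices as a transitive set dominating everything else. These last vertices lie in no cycle, and hence in no copy of $H$.

\medskip\noindent\textbf{There are few copies.}
Consider a copy of $H$ in $T$, and let $S$ be the set of its vertices in main parts. If some main part contained two of them, then $S$ would be a $K$-cluster. This would give $S=V(H)$, and $H$ would be $2$-colorable. Similarly, if an auxiliary part contained at least two vertices of the copy, these vertices would form a transitive $K$-cluster, which is impossible. So each part contains at most one vertex of the copy, and $|S|\le2k<K$.

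It follows that $H-S$ is strongly connected, so it lies in a single $Z_j$. A vertex of $S$ in a part not listed in the $j$th constraint would have all of its out-neighbors in $S$, and deleting them would destroy strong connectivity. So there is no such vertex. Only $h$ parts remain available, and the copy has one vertex in each. By the choice of $v_1,\dots,v_{2k}$, the set $S$ violates the $j$th constraint, which must therefore be (c). Hence $T$ has at most $h!\,(n/m)^h/\tow(p)\le n^h/\tow(p)$ labeled copies of $H$.

\medskip\noindent\textbf{The tournament is far from being $H$-free.}
Suppose that fewer than $\varepsilon n^2$ reversals make $T$ $H$-free. Picking a random representative for each vertex of $T_0$ shows that at most $2\varepsilon m^2|U|^2$ reversals make $T_0$ $H$-free. Fix such a set of reversals, and pick a random vertex in each auxiliary part. If $\varepsilon m^2<1/8$, then by Markov's inequality there is a choice in which no reversed edge joins two picked vertices, and at most $8\varepsilon m^2|U|$ reversed edges join picked vertices to main parts.

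Let $U^\circ$ consist of the elements of $U$ none of whose copies in the main parts lies on one of these last edges. After the reversals, copies of elements of $U^\circ$ violate no constraint, since together with the picked vertices in the corresponding $Z_j$ they would form a copy of $H$.

Let $R'_\kappa$ consist of the pairs $(u,v)\in R_\kappa\cap(U^\circ)^2$ such that no edge representing $\kappa(u,v)$ was reversed. Then
\[
\sum_\kappa|R_\kappa\setminus R'_\kappa|\le18|\K|\varepsilon m^2|U|^2 .
\]
We claim that $\R'$ is closed. If the hypotheses of a rule hold in $\R'$, then all its variables are mapped to $U^\circ$ and its conclusion holds in $\R$. Suppose that an edge representing the conclusion was reversed. Take a placement of the rule at the entry of this edge, and the corresponding copies of the variables. The edges representing the hypotheses were not reversed. By (a), no other edge among these copies was reversed either. So these copies violate a constraint of type (b), a contradiction.

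By Bertrand's postulate we can choose $p$ between $\eta/(36|\K|m^2\varepsilon)$ and twice this number. Then Lemma \ref{lem:key} gives $R'_\bot\ne\emptyset$, and so (c) is violated by copies of elements of $U^\circ$. This contradiction completes the proof.
\end{proof}

\section{A Tower of Implications}\label{sec:key}

In this section we prove Lemma \ref{lem:key}. The kinds and rules will not depend on any parameter, and all constants implicit in $O(\cdot)$ are absolute. We choose, in this order, a large constant $C$, a small $\theta>0$, a large integer $d_0$ and a small $\eta>0$. We then let $p$ be a large prime, and identify $\F_p$ with $\{0,\dots,p-1\}$.

\subsection{The structure}

Put $L_t=2^{d_t}$ and $d_{t+1}=\lfloor L_t^{1/C}\rfloor$. For large $d_0$ we have $d_{t+1}/(2C)\ge2^{d_t/(2C)}$, so $d_t\ge\tow(t)$. An element $u\in U$ consists of the following data, all arbitrary:
\begin{itemize}
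\item a \emph{color} $c(u)\in\F_p^{10}$;
\item a constant number of \emph{guard registers}, with values in $\F_p$;
\item for each \emph{level} $0\le t<p$, a list $Y_t(u)$ of $21$ registers with values in $\F_2^{L_t}$.
\end{itemize}
The \emph{tag} of a pair is $\tau(u,v)=\ip{c(u)}{c(v)}$. It determines the level about which the pair carries information.

Below we specify three quadratic maps over the alphabet $\F_2^{L_t}$, each with $k=7$. They give a bounded list of features of $Y_t$, with the same names at every level. We write $f_t(u)$ for feature $f$ of $Y_t(u)$. The first register is called $g$, and the sum of the first three is called $\su$. In the same way, $f_*(u)$ denotes a feature of the guard registers. The ten coordinates of $c(u)$ also count among the features $f_*$.

Fix $t\ge1$, and use the code of Section \ref{sec:prelim} with $d=d_t$. A \emph{statement} is either an integer $i\in[L_t]$ or a nonempty set $X$ of at most $r(d+1)$ positions. Two strings $y,y'\in\F_2^{L_t}$ \emph{agree on $i$} if their first $i$ bits are equal. They \emph{agree on $X$} if $y(\alpha)=y'(\alpha)$ for all $\alpha\in X$. Statements $\sigma_1,\sigma_2$ \emph{yield} $\sigma$ in either of two cases:
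\begin{itemize}
\item all three are sets and $\sigma=\sigma_1\cup\sigma_2$;
\item $\sigma=i$, the statement $\sigma_2$ is a set that decodes $i$, and either $i=1$ or $\sigma_1=i-1$.
\end{itemize}
In both cases, strings that agree on $\sigma_1$ and on $\sigma_2$ agree on $\sigma$.

Statements have natural encodings by bit strings of some length $m_t=d^{O(1)}$. We let strings that are not proper encodings stand for the statement $1$. We take $m_t>r(d+1)$ large enough that there are fewer than $q_t/4$ statements, where $q_t=2^{m_t}$. The \emph{key} $a_t(u)\in\F_{q_t}^{10}$ consists of the first $10m_t$ bits of $g_{t-1}(u)$. This makes sense for large $C$, as $d_t^C\le L_{t-1}$. Let $\sigma_t(u,v)$ be the statement encoded by $\ip{a_t(u)}{a_t(v)}$. Also read the first $r(d+1)+1$ bits of $a_t(u)$ as a position $\alpha_t(u)$ and a bit $b_t(u)$.

The kinds and their meanings in $\R$ are as follows. In the first three lines $t=\tau(u,v)$, and the relation is false if $t=0$.
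\begin{center}
\begin{tabular}{ll}
$\Bit^f(u,v)$: & the string $y=f_t(u)$ satisfies $y(\alpha_t(v))=b_t(v)$,\\
$\Agr^f(u,v)$: & $f_t(u)$ and $g_t(v)$ agree on $\sigma_t(u,v)$,\\
$\Eq^f(u,v)$: & $f_t(u)=g_t(v)$,\\
$\Eq^f_0(u,v)$: & $f_0(u)=g_0(v)$,\\
$\Eq^f_*(u,v)$: & $f_*(u)=g_*(v)$,\\
$\bot(u,v)$: & $g_{p-1}(u)=g_{p-1}(v)$.
\end{tabular}
\end{center}
The relation $R_\bot$ has density $2^{-L_{p-1}}$, which gives Item 1 of Lemma \ref{lem:key}.

\subsection{The rules}

A \emph{short link} between feature $f$ of $u$ and feature $f'$ of $v$ is a triple of hypotheses
\[
\Eq^f(u,z),\qquad \Eq^g(z',z),\qquad \Eq^{f'}(v,z'),
\]
with new variables $z,z'$. A \emph{long link} consists of two short links meeting at feature $g$ of another new variable. Links of types $\Eq_0$ and $\Eq_*$ are defined in the same way. Links are paths of length $3$ or $6$. Hence we can \emph{attach a certificate} to any bipartite graph and keep it simple and bipartite: we add variables for the dealers and verifiers, and express each equality in (\ref{eq:cert}) by a link of the appropriate parity.

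For every feature $f$ we want to enforce the following implications. In each of them, all the displayed pairs, including the conclusion, are required to have the same tag $t\ge1$.
\begin{itemize}
\item[(R1)] $\Bit^f(u,s)$ and $\Bit^g(v,s')$ imply $\Agr^f(u,v)$, provided that $\alpha_t(s)=\alpha_t(s')$, $b_t(s)=b_t(s')$ and $\sigma_t(u,v)=\{\alpha_t(s)\}$.
\item[(R2)] $\Agr^f(u,v_i)$, $\Agr^g(u_i,v_i)$ and $\Agr^g(u_i,v)$, for $i=1,2$, imply $\Agr^f(u,v)$, provided that for each $i$ the three pairs have the same statement $\sigma_i$, and that $\sigma_1,\sigma_2$ yield $\sigma_t(u,v)$.
\item[(R3)] $\Agr^f(u,v_1)$, $\Agr^g(u_1,v_1)$ and $\Agr^g(u_1,v)$ imply $\Eq^f(u,v)$, provided that the three pairs all have the statement $L_t$.
\end{itemize}
These implications are true in $\R$. To turn them into rules, we must express the provisos and the conditions on the tags by hypotheses.

Each proviso depends only on the keys of at most six variables. It is checked by a nondeterministic Boolean circuit of size $d_t^{O(1)}$, which is less than $d_t^C\le L_{t-1}$ for large $C$. Introduce an unknown for each gate and each guessed bit, and write a quadratic equation over $\F_2$ for each gate and for the output. The unknowns fit in one block of length $L_{t-1}$, and so do the equations. Thus the proviso says that the inputs $g_{t-1}(\cdot)$ of its variables are solvable for some quadratic map over $\F_2^{L_{t-1}}$ with $k=7$. These are the three maps promised above. We attach the corresponding certificate, in two versions. The version for $t=1$ uses links of type $\Eq_0$. The version for $t\ge2$ uses links of type $\Eq$, all of whose pairs are required to have tag $t-1$.

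The requirements on the tags, including the equation $t=1$ in the first version, form a system of boundedly many quadratic equations over $\F_p$. Its inputs are the color coordinates of all the variables introduced so far, and $t$ is one more unknown. We attach a certificate for this system, using the guard registers and links of type $\Eq_*$. We call it the \emph{guard}. It imposes no condition on the tags of its own pairs.

The last rule, which we also provide with a guard, is the following.
\begin{itemize}
\item[(R4)] A short link of type $\Eq$ between the features $g$ of $u$ and of $v$, all of whose pairs have tag $p-1$, implies $\bot(u,v)$.
\end{itemize}
This gives a fixed finite list of rules, and $\R$ is closed under them. Indeed, suppose that the hypotheses of a rule hold. By Lemma \ref{lem:cert}, the guard shows that the tags are as required for some $t\in\F_p$. This settles (R4). In the other rules, the $\Bit$ or $\Agr$ hypotheses give $t\ne0$. The remaining links then express equalities at level $t-1$. So the proviso holds by Lemma \ref{lem:cert}, and hence so does the conclusion.

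\subsection{Proof of Lemma \ref{lem:key}}

Let $\R'$ be as in Item 2 of the lemma, and call the pairs in the sets $R_\kappa\setminus R'_\kappa$ \emph{missing}. Let $D_0$ be the set of elements that lie in more than $\theta|U|/p$ missing pairs. It has density at most $2\eta/\theta$ in $U$. We start with the links that do not involve tags.

\begin{claim}\label{cl:direct}
Let $\iota\in\{0,*\}$, and let $D'\supseteq D_0$ have density at most $\theta$ in the fiber $\{g_\iota=y\}$. If $u,v\notin D'$ and $f_\iota(u)=f'_\iota(v)=y$, then these features are joined in $\R'$ by short and long links of type $\Eq_\iota$ that avoid $D'$.
\end{claim}

\begin{proof}
The fiber has at least $|U|/p$ elements, since $p\ge2^{L_0}$. Choose $z$ and then $z'$ in the fiber. Each must avoid $D'$ and must not form a missing pair with at most two given elements outside $D_0$. This excludes at most a $3\theta$-fraction of the fiber. For a long link, use any element of the fiber outside $D'$ as the middle variable.
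\end{proof}

\begin{claim}\label{cl:guard}
There is a set $D\supseteq D_0$ of density $\beta=O(\eta/\theta^3)$ such that, whenever elements outside $D$ satisfy the tag requirements of a rule, its guard can be satisfied in $\R'$.
\end{claim}

\begin{proof}
Call $y\in\F_p$ bad if $D_0$ has density more than $\theta$ in $\{g_*=y\}$. Obtain $D_1$ from $D_0$ by adding all elements for which some feature $f_*$ has a bad value. Obtain $D$ from $D_1$ by adding all elements having a color coordinate $y$ such that $D_1$ has density more than $\theta$ in $\{\su_*=y\}$. By Markov's inequality, $D_1$ and $D$ have densities $O(\eta/\theta^2)$ and $O(\eta/\theta^3)$.

Take the random certificate of Lemma \ref{lem:cert}, and choose all other data of its dealers and verifiers uniformly. Each of them lies in $D_1$ with probability at most $\theta$. There are boundedly many of them, so for some choice all avoid $D_1$. Claim \ref{cl:direct}, with $D'=D_0$, now supplies all the links.
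\end{proof}

Call $y\in\F_2^{L_t}$ \emph{poor} (at level $t$) if $D$ has density more than $\theta$ in $\{f_t=y\}$ for some feature $f$. Let $P_t$ be the set of all $u$ such that some $f_t(u)$ is poor. Let $P'_t$ be the set of all $u$ such that $P_t$ has density more than $\theta$ in $\{\su_t=g_t(u)\}$. The $Y_t$ are independent, so the functions $\E[1_D\mid Y_t]-\beta$ are orthogonal projections of $1_D$ onto mutually orthogonal subspaces. Their variances therefore sum to at most $\beta$. As $\beta\le\theta/2$, the inequalities of Chebyshev and Markov give
\begin{equation}\label{eq:poor}
\sum_{t}\frac{|P_t|+|P'_t|}{|U|}=O(\beta/\theta^3).
\end{equation}
It is important that this bound does not grow with $p$.

We will define sets $N_0=\emptyset,N_1,\dots,N_{p-1}$ with the following property.
\begin{itemize}
\item[(N)] Membership in $N_t$ depends only on the color, $Y_{t-1}$ and $Y_t$. In every fiber of $Y_t$, the set $N_t$ has density $O(q_t^{-5}+\theta^{-2}p^{-8})$.
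\end{itemize}
Once $N_0,\dots,N_t$ are defined, put $M_{-1}=\emptyset$ and
\[
M_t=\bigcup_{s\le t}(P_s\cup P'_s\cup N_s),\qquad \Lambda_t=U\setminus(D\cup M_{t-1}\cup P_t\cup N_t).
\]
By (\ref{eq:poor}), (N) and the choice of the constants, $M_t$ has density at most $\theta$. Membership in $M_t$ does not depend on the levels above $t$. It follows that
\begin{equation}\label{eq:dense}
\text{$\Lambda_t$ has density at least $1-4\theta$ in $U$, and in $\{\su_t=g_t(u)\}$ for every $u\notin M_t$.}
\end{equation}

\begin{claim}\label{cl:main}
The sets $N_t$ can be chosen so that the following holds for each $t$. If $u,v\in\Lambda_t$ and $f_t(u)=f'_t(v)$, then these features are joined in $\R'$ by short and long links that avoid $D$. The links have type $\Eq_0$ if $t=0$. Otherwise they have type $\Eq$ and all their pairs have tag $t$.
\end{claim}

This claim finishes the proof of Lemma \ref{lem:key}. Indeed, take any $u\in\Lambda_{p-1}$ and link its feature $g$ to itself. Then (R4) and Claim \ref{cl:guard} give $(u,u)\in R'_\bot$.

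\begin{proof}[Proof of Claim \ref{cl:main}]
The case $t=0$ is Claim \ref{cl:direct} with $D'=D$. Let $t\ge1$ and assume the claim for $t-1$. We drop the subscript $t$ from $f,g,a,\sigma,\alpha,b$ and $q$.

Put $U'=U\setminus(D\cup M_{t-1})$, a subset of $\Lambda_{t-1}$. \emph{The implications (R1)--(R3), with tag $t$, hold in $\R'$ for elements of $U'$.} To see this, suppose that the proviso holds. By Lemma \ref{lem:cert} and (\ref{eq:dense}), it has a valid certificate whose at most nine dealers and verifiers lie in $\Lambda_{t-1}$. The induction hypothesis supplies the links, and Claim \ref{cl:guard} supplies the guard. So the rule applies.

\medskip\noindent\textbf{Step 1: single positions.}
Let $w(c)$ be the density of $U\setminus U'$ among the elements of color $c$. The mean of $w$ is at most $2\theta$. Call $u$ \emph{usable} if $u\in U'$ and $c(u)$ is not $\theta$-exceptional for $w$. We say that $(u,f)$ \emph{loses} a position $\alpha$ if there is no $s\in U'$ such that $\tau(u,s)=t$, $\alpha(s)=\alpha$, and $\Bit^f(u,s)$ holds in $\R'$.

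Let $u$ be usable. Among the $|U|/p$ elements $s$ with $\tau(u,s)=t$, the pair $(\alpha(s),b(s))$ is uniformly distributed. At most a $3\theta$-fraction of these elements lie outside $U'$, and at most a $\theta$-fraction form a missing pair with $u$. Hence the fraction of positions lost by $(u,f)$ is at most $8\theta\le1/40$. From (R1) we get the following.
\begin{itemize}
\item[($\ast$)] Let $u,v$ be usable, with $\tau(u,v)=t$, $f(u)=g(v)$ and $\sigma(u,v)=\{\alpha\}$. If neither $(u,f)$ nor $(v,g)$ loses $\alpha$, then $\Agr^f(u,v)$ holds in $\R'$.
\end{itemize}

\noindent\textbf{Step 2: a supply of intermediate elements.}
Fix a value $y$ that is not poor, and let $U_y=\{g=y\}$. Each of $D$ and $M_{t-1}$ has density at most $\theta$ in $U_y$. So by Lemma \ref{lem:hyp}, all but a $3\theta$-fraction of $U_y$ is usable. Call a color \emph{rich} if at least half of the elements of $U_y$ with this color are usable. All but a $6\theta$-fraction of the colors are rich.

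Let $c$ be a color, and let $X$ be a possibly empty set of at most $r(d+1)$ positions. There are at most $q/4$ such sets. Let $\Pi(c,X)\subseteq\F_q^{10}$ be the set of keys of the usable $v\in U_y$ of color $c$ for which $(v,g)$ loses no position of $X$. Call $\Pi(c,X)$ \emph{large} if it has density at least $1/q$. The key is uniform among the elements of $U_y$ of a given color, so $\Pi(c,\emptyset)$ is large when $c$ is rich.

Let $\Exc(c)$ be the set of keys that are $\frac1{2q}$-exceptional for some large $\Pi(c,X)$. By Lemma \ref{lem:hyp} we have $|\Exc(c)|\le2q^5$, and
\begin{equation}\label{eq:supply}
|\Hyp(a,s)\cap\Pi(c,X)|\ge q^8/2\quad\text{for all $a\notin\Exc(c)$, all $s$, and all large $\Pi(c,X)$.}
\end{equation}
Call $u\in U$ \emph{ready} for $y$ if $c(u)\ne0$ and at least half of the colors $c\in\Hyp(c(u),t)$ are rich and satisfy $a(u)\notin\Exc(c)$. This depends only on the color and the key of $u$. If a color is not $\theta$-exceptional for the set of rich colors, then at least $3/4$ of its hyperplane is rich. By Markov's inequality, all but an $8q^{-5}$-fraction of the keys then give a ready element. Thus readiness fails for an $O(q^{-5}+\theta^{-2}p^{-8})$-fraction of the pairs (color, key).

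\medskip\noindent\textbf{Step 3: equality of long strings.}
We prove the following.
\begin{itemize}
\item[($\ast\ast$)] If $u_0,z$ are usable and ready for $y$, with $\tau(u_0,z)=t$ and $f'(u_0)=g(z)=y$, then $\Eq^{f'}(u_0,z)$ holds in $\R'$.
\end{itemize}
By readiness and Lemma \ref{lem:hyp}, there are rich colors $c',c''$ with
\[
\ip{c(u_0)}{c'}=\ip{c'}{c''}=\ip{c''}{c(z)}=t,\qquad a(u_0)\notin\Exc(c'),\qquad a(z)\notin\Exc(c'').
\]
Call $(u,f)$ \emph{left} if $u$ is usable, $f(u)=y$, $\ip{c(u)}{c'}=t$ and $a(u)\notin\Exc(c')$. Call $v$ \emph{right} if $v\in U_y$ is usable, $\ip{c''}{c(v)}=t$ and $a(v)\notin\Exc(c'')$. In particular, $(u_0,f')$ is left and $z$ is right. Call $X$ \emph{common} if both $\Pi(c',X)$ and $\Pi(c'',X)$ are large. The empty set is common.

Let $(u,f)$ be left, let $v$ be right, let $X$ be common, and let $\sigma$ be any statement, encoded by $s\in\F_q$. Remove $\Exc(c')\cup\Exc(c'')$ from each of the sets
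\[
\Hyp(a(u),s)\cap\Pi(c',X)\qquad\text{and}\qquad\Hyp(a(v),s)\cap\Pi(c'',X).
\]
By (\ref{eq:supply}), at least $q^8/4$ keys remain in each. By Lemma \ref{lem:hyp}, we can pick one from each with inner product $s$. These are the keys of a right element $v_1$ of color $c'$ and a left $(u_1,g)$ of color $c''$, neither of which loses a position of $X$. The pairs $(u,v_1)$, $(u_1,v_1)$ and $(u_1,v)$ all have tag $t$ and statement $\sigma$. We call these three pairs a \emph{$(\sigma,X)$-path}.

Now let $(u,f)$ be left and $v$ right, with $\tau(u,v)=t$. We show that $\Agr^f(u,v)$ holds in $\R'$ in each of two cases.

\emph{Case 1: $\sigma(u,v)$ is a subset of a common set $X$, and neither $(u,f)$ nor $(v,g)$ loses a position of $X$.} We use induction on $|\sigma(u,v)|$. For a single position this is ($\ast$). Otherwise write $\sigma(u,v)=X_1\cup X_2$ with $X_1,X_2$ smaller, and take an $(X_1,X)$-path and an $(X_2,X)$-path. The induction hypothesis applies to all six of their pairs, and (R2) gives the conclusion.

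\emph{Case 2: $\sigma(u,v)$ is an integer $i$.} We use induction on $i$. Consider any usable $v_1,u_1\in U_y$ of colors $c',c''$. At most $1/10$ of the positions are lost by one of $(u,f)$, $(v,g)$, $(v_1,g)$ and $(u_1,g)$. By Lemma \ref{lem:code}, some set $X$ of at most $r(d+1)$ other positions decodes $i$. Since both colors are rich, such pairs $(v_1,u_1)$ make up at least a quarter of all pairs in $U_y$ with these colors. There are at most $q/4$ choices of $X$, so a single $X$ serves at least a $1/q$-fraction of all these pairs.

This $X$ is common, it decodes $i$, and neither $(u,f)$ nor $(v,g)$ loses any of its positions. Take an $(X,X)$-path. Case 1 applies to its pairs. If $i>1$, take also an $(i-1,\emptyset)$-path, to whose pairs the induction hypothesis applies. If $i=1$, use the first path twice. Again (R2) gives the conclusion.

Finally, take an $(L_t,\emptyset)$-path between $(u_0,f')$ and $z$. Case 2 and (R3) give ($\ast\ast$).

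\medskip\noindent\textbf{Step 4: links.}
Let $W_y$ be the set of colors of the usable elements of $U_y$ that are ready for $y$. It has density at least $1-4\theta$. Call $u$ \emph{linkable} for $y$ if it is usable and ready for $y$, and at least half of $\Hyp(c(u),t)$ lies in $W_y$. By Lemma \ref{lem:hyp}, the last condition fails for an $O(\theta^{-2}p^{-8})$-fraction of the colors.

Let $u,v$ be linkable for $y$, with $f(u)=f'(v)=y$. By Lemma \ref{lem:hyp}, there are colors in $\Hyp(c(u),t)\cap W_y$ and $\Hyp(c(v),t)\cap W_y$ with inner product $t$. Take usable and ready $z,z'\in U_y$ with these colors. Three applications of ($\ast\ast$) show that $u,z,z',v$ is a short link in $\R'$. Most elements of $U_y$ are linkable for $y$, and any one of them can serve as the middle of a long link.

Let $N_t$ consist of all $u$ whose color is $\theta$-exceptional for $w$, together with all $u$ for which some non-poor value $y=f(u)$ has the following property: $u$ is not ready for $y$, or less than half of $\Hyp(c(u),t)$ lies in $W_y$. The color and the key are independent of $Y_t$, so the estimates above give (N). Every $u\in\Lambda_t$ is linkable for the value of each of its features, and the claim follows.
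\end{proof}

\section{The Upper Bound}\label{sec:upper}

The following theorem, together with Theorem \ref{thm:lower} and the polynomial bound of \cite{FGSY}, proves Theorem \ref{thm:main}.

\begin{theorem}\label{thm:upper}
For every oriented graph $H$ and all small $\varepsilon$, we have $1/f^*_H(\varepsilon)\le\tow(O(1/\varepsilon))$.
\end{theorem}

For vertex sets $X,Y$ in a tournament, let $d(X,Y)$ be the fraction of pairs $(x,y)\in X\times Y$ with $x\to y$. Regularity of pairs refers to this density. A \emph{cylinder} $W_1\times\dots\times W_k$ is $\gamma$-regular if all the pairs $(W_i,W_j)$ with $i\neq j$ are $\gamma$-regular.

\begin{lemma}[Duke, Lefmann and R\"odl \cite{DLR}; see also \cite{CF}]\label{lem:DLR}
Let $0<\gamma<1/2$, and let $V_1,\dots,V_k$ be large disjoint vertex sets. For some $\beta\ge\exp(-(k/\gamma)^{O(1)})$, the product $V_1\times\dots\times V_k$ can be partitioned into at most $1/\beta$ cylinders $W_1\times\dots\times W_k$ with $|W_i|\ge\beta|V_i|$, so that all but a $\gamma$-fraction of the tuples lie in $\gamma$-regular cylinders.
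\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:upper}]
Let $T$ be a large $n$-vertex tournament that is $\varepsilon$-far from being $H$-free. Choose $\gamma_0=\varepsilon^{O_h(1)}$ small enough for the counting lemma on $h$ parts with densities at least $\varepsilon/80$.

Every large set $W\subseteq V(T)$ contains disjoint sets $W^1,\dots,W^h$ of size at least $\zeta|W|$, where $\zeta=\exp(-\varepsilon^{-O_h(1)})$, that are pairwise $\gamma_0$-regular and satisfy $d(W^a,W^b)\ge1/2$ for $a<b$. To find them, split $W$ into $2^{h-1}$ nearly equal parts and take a $\gamma_0$-regular cylinder from Lemma \ref{lem:DLR}. Then take a transitive set of size $h$ in the tournament of majority directions between its sides. Put $\gamma=\zeta\gamma_0/2$.

For a partition $\mathcal P$ of $V(T)$, let $d_{\mathcal P}(u,v)$ be the density from the part of $u$ to the part of $v$. Put $\Phi(\mathcal P)=\E_{u,v}[d_{\mathcal P}\ln d_{\mathcal P}]\in[-1/e,0]$. If $\mathcal P'$ refines $\mathcal P$, then
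\[
\Phi(\mathcal P')-\Phi(\mathcal P)=\E\,\psi(d_{\mathcal P'},d_{\mathcal P}),\qquad\text{where }\psi(x,y)=x\ln(x/y)-x+y .
\]
The function $\psi$ is nonnegative and convex in $x$, and $\psi(x,y)\ge y/3$ when $x\le y/4$.

Start with a partition into $O(1/\varepsilon)$ parts of size at most $\varepsilon n/10$. Given $\mathcal P$, let $V_1,\dots,V_k$ be its parts of size at least $\varepsilon n/(10|\mathcal P|)$, and apply Lemma \ref{lem:DLR} to them. Let $\mathcal P'$ be the refinement of $\mathcal P$ by all sides of all the cylinders. If $\Phi(\mathcal P')>\Phi(\mathcal P)+\varepsilon/100$, repeat with $\mathcal P'$. The process stops within $100/\varepsilon$ steps, and each step costs a bounded number of exponentials. So at the end $|\mathcal P|$ and $1/\beta$ are at most $\tow(O(1/\varepsilon))$.

Let $W_1\times\dots\times W_k$ be the cylinder containing a uniformly random tuple $(x_1,\dots,x_k)$. Given the cylinder, the conditional expectation of $d_{\mathcal P'}(x_i,x_j)$ is $d(W_i,W_j)$. Call an edge from $V_i$ to $V_j$, $i\ne j$, \emph{light} if $d(W_i,W_j)\le d(V_i,V_j)/4$. By Jensen's inequality, the expected number of light edges is at most $3\varepsilon n^2/100$. So we can fix a $\gamma$-regular cylinder with at most $\varepsilon n^2/10$ light edges.

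Now modify $T$ as follows. Whenever $d(W_i,W_j)<\varepsilon/40$, reverse all edges from $V_i$ to $V_j$. Each of these edges is light or lies in a pair with $d(V_i,V_j)\le\varepsilon/10$. Next, add the at most $\varepsilon n/10$ vertices of the small parts to $V_1$, and orient their edges to each other $V_j$ in the majority direction of $(W_1,W_j)$. Finally make each $V_i$ transitive. Fewer than $\varepsilon n^2$ edges were reversed, so the new tournament contains a copy of $H$.

The vertices of this copy in each $V_i$ form an acyclic set. Assign them, in a topological order, to the sets $W_i^1,\dots,W_i^h$ found above inside $W_i$. Every edge of $H$ then corresponds to a $\gamma_0$-regular pair of density at least $\varepsilon/80$ in $T$. Each of the sets has size at least $n/\tow(O(1/\varepsilon))$, and the counting lemma completes the proof.
\end{proof}

\section{Examples and the Hardness of Recognizing Them}\label{sec:np}

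A vertex \emph{distinguishes} two others if it dominates exactly one of them. We use two observations about a $K$-cluster $S=A\cup B$. A vertex that distinguishes two vertices of one interval lies in $S$. Consequently, if $u,v$ lie in one interval of $A$, then every vertex forming a cyclic triangle with them lies in $B$.

\begin{proof}[Proof of Corollary \ref{cor:examples}]
In a large Paley tournament, and with high probability in a uniformly random one, every ordered pair of vertices is joined by at least $h/5$ directed paths of length two, and no $h/5$ vertices form a transitive set. For Paley tournaments these are standard consequences of character sum estimates. Such a tournament is $K$-strong. Each of its edges lies in at least $h/5$ cyclic triangles, so by the second observation it has no $K$-cluster at all. Thus it is $K$-prime and not $2$-colorable, and Theorem \ref{thm:main} applies.

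Now let $H$ be $H(k,N)$ for some $k\ge2$, or the tournament of Item 3. Denote the classes by $V_1,\dots,V_k$ and put $a=\lceil3\log_2N\rceil$. Chernoff's bound and union bounds show that the following hold with high probability.
\begin{itemize}
\item[(P1)] Every vertex has at least $N/3$ in-neighbors and $N/3$ out-neighbors in every other class. Any two vertices are distinguished by at least $N/5$ vertices of some class. Any two vertices of one class form a cyclic triangle with at least $N/5$ vertices of every other class.
\item[(P2)] There are no two sets of size $a$, from different classes, such that one dominates the other or their union is transitive.
\item[(P3)] No vertex is homogeneous to $\lceil\sqrt N\,\rceil$ consecutive vertices of another class.
\end{itemize}
For (P2), the expected number of offending pairs of sets is at most $k^2N^{2a}4^a2^{-a^2}=o(1)$.

Delete fewer than $K$ vertices, and let $u,v$ be among those that remain. Take $a$ out-neighbors of $u$ in one class and $a$ in-neighbors of $v$ in one class. If the two classes differ, then (P2) gives an edge from the first set to the second. If they coincide, then by (P2) all but $2a$ vertices of another class have an in-neighbor in the first set and an out-neighbor in the second. So $H$ is $K$-strong.

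Let $S=A\cup B$ be a $K$-cluster. By (P1), $S$ contains $N/5$ vertices of some class, say $V_1$. Two of them lie in the same interval, say of $A$. By (P1) again, $B$ contains $N/5$ vertices of every other class. For $k\ge3$ this contradicts (P2), so there is no $K$-cluster and Item 2 follows.

Let $k=2$. Some interval of $B$ contains $a$ vertices of $V_2$. By (P2), fewer than $a$ vertices of $V_1$ lie in $B$ and fewer than $2a$ lie outside $S$. So $A$ contains all but $3a$ vertices of $V_1$, and some interval of $A$ contains $3\lceil\sqrt N\,\rceil$ consecutive vertices of $V_1$, none of them among the first three. A vertex of $V_2$ lying in $A$ or outside $S$ would now contradict (P3). Hence $V_2\subseteq B$, and symmetrically $V_1\subseteq A$. This shows that $H$ is $K$-prime and that $\{V_1,V_2\}$ is its only possible $2$-coloring. In Item 3 one of the classes contains a cyclic triangle, so there is no $2$-coloring.
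\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:NP}]
By the preceding proof, we can fix a $K$-strong $K$-prime tournament $W$ that satisfies (P1) and has a unique $2$-coloring, whose classes $Y,Z$ have the same constant size $N\ge100K^2$.

Deciding whether a $3$-uniform hypergraph $G$ has a $2$-coloring with no monochromatic edge is NP-hard \cite{Lovasz}. We may assume that $G$ is connected, since two components can be joined by an edge that contains a new vertex.

We build a tournament $H$ from $G$. For each vertex $v$ of $G$ take a set $Y_v$, and for each edge $e\ni v$ take a set $Z_{e,v}$. Let $Y_v\cup Z_{e,v}$ span a copy $W_{e,v}$ of $W$, with $Y_v$ playing the role of $Y$. In $Z_e=\bigcup_{v\in e}Z_{e,v}$, let the $i$th vertices of the three sets form a cyclic triangle, and let the $i$th triangle dominate the $j$th for $i<j$. Orient all remaining edges according to a fixed linear order of the sets $Y_v$ and $Z_e$.

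Given a proper coloring of $G$, give each $Z_{e,v}$ the color of $v$ and give $Y_v$ the other color. This is a $2$-coloring of $H$. Conversely, by the uniqueness of the $2$-coloring of $W$, every $2$-coloring of $H$ has this form, and the cyclic triangles show that the coloring of $G$ is proper. By Theorem \ref{thm:main}, it remains to show that $H$ is $K$-strong and $K$-prime.

After the deletion of fewer than $K$ vertices, each $W_{e,v}$ is still strongly connected. Copies with the same $v$ still intersect, and copies with the same $e$ are still joined by a cyclic triangle. Since $G$ is connected, $H$ is $K$-strong.

Let $S$ be a $K$-cluster, and let $x,x'$ lie in one of its intervals. We first show that some interval contains two vertices of a single copy $W_{e,v}$. We may assume that $x,x'$ do not lie in a common copy. It is then enough to find more than $2K$ vertices of one copy that distinguish them. Unless $x\in Z_{e,v}$ and $x'\in Z_{e',v}$ for the same $v$, one of $x,x'$ lies in a copy to whose other class the second vertex is homogeneous, and (P1) applies. In the remaining case, let $x$ and $x'$ be the $i$th and $j$th vertices of their sets, with $Z_e$ preceding $Z_{e'}$. If $i\ne j$, then at least $N/5$ vertices of $Y_v$ distinguish them by (P1). If $i=j$, then they are distinguished by the $N-i$ vertices of $Z_{e,v}$ after $x$ and by the $i-1$ vertices of $Z_{e',v}$ before $x'$.

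Whenever an interval contains two vertices of $W_{e,v}$, the trace of $S$ on this copy is a $K$-cluster of it, and so $S$ contains the whole copy. Some interval then contains two vertices of $Y_v$, so $S$ contains $W_{e',v}$ for all $e'\ni v$. Also, some interval contains at least $N/(2K)$ vertices of $Z_{e,v}$. Every vertex of a triangle strictly between the first and the last of these distinguishes them, and hence lies in $S$. As $N/(2K)-2>2K$, for each $v'\in e$ some interval contains two vertices of $Z_{e,v'}$. Since $G$ is connected, repeating this argument gives $S=V(H)$. Thus $H$ is $K$-prime.
\end{proof}

\end{document}
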